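\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,enumitem}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\pp}{\mathbf p}
\newcommand{\qq}{\mathbf q}
\newcommand{\ff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\load}{\operatorname{load}}

\begin{document}
\title{Local Graph Clustering Beyond the Cheeger Barrier\\ in Time Almost Linear in the Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A local clustering algorithm receives one node of an unknown cluster of volume at most $k$ and conductance at most $\phi$, and must find a comparable cluster without reading the whole graph. PageRank, its $\ell_1$-regularized form and related diffusions take time almost linear in $k$, but they only guarantee conductance about $\sqrt\phi$. We show that this square root can be avoided, with no assumption on the structure of the graph or the cluster. For every fixed $\epsilon>0$, we find a set of conductance $\phi^{1-\epsilon}\operatorname{polylog}k$ in time $k^{1+\epsilon}\operatorname{poly}(1/\phi)$. The set contains the seed and lies almost entirely inside the target. The algorithm runs PageRank on an auxiliary network in which regions discovered earlier are replaced by shallow random trees. This network does not depend on the seed, and it is only ever accessed locally.
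\end{abstract}

\section{Introduction}
Local graph clustering has a standard benchmark, due to Spielman and Teng \cite{ST13}. A graph contains an unknown set $S$ of volume at most $k$ and conductance at most $\phi$. Given a random node of $S$, one must find a set of small conductance in time almost linear in $k$, up to factors polynomial in $1/\phi$. The approximate personalized PageRank algorithm of Andersen, Chung and Lang \cite{ACL06} achieves conductance $O(\sqrt{\phi\log k})$ in time about $k/\phi$.

Much is now known about the running time. Evolving sets reduce it to about $k/\sqrt\phi$ \cite{AP09}. Fountoulakis, Roosta-Khorasani, Shun, Cheng and Mahoney \cite{FRSCM19} recast the PageRank algorithm as an $\ell_1$-regularized quadratic program, which separates the cluster from the method used to compute it. The resulting question of acceleration \cite{FY22} was answered in \cite{CWY26,Zhou26}, and Li, Xu, Yang and Zhou \cite{LXYZ26} reached time $k^{1+o(1)}$ with idealized linear solves.

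The quality of the output has changed much less. Oveis Gharan and Trevisan \cite{OT12} and Kwok and Lau \cite{KL12} obtain conductance $O(\sqrt{\phi/\epsilon})$ in time $k^{1+O(\epsilon)}\operatorname{poly}(1/\phi)$. The square root common to all these bounds is called the Cheeger barrier. Global algorithms avoid it \cite{LR99}. Fast local algorithms avoid it when they are given a seed \emph{set} that already covers much of $S$ \cite{AL08,OZ14}, or when a random walk mixes in $S$ before it escapes \cite{ZLM13,OZ14}. Closest to our goal is the capacity releasing diffusion of Wang, Fountoulakis, Henzinger, Mahoney and Rao \cite{CRD17}. It requires a smoothness condition: every subset of at most half of $S$ must have polylogarithmically more edges to the rest of $S$ than to the outside. Its authors expected this condition to be unnecessary.

\emph{Our contribution is to break the Cheeger barrier for every target set, from a single seed, in time almost linear in $k$.} For every fixed $\epsilon>0$, Theorem~\ref{thm:main} gives an algorithm that returns a set $X$ containing the seed, with
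\[
\Phi(X)\le C\phi^{1-\epsilon}\log^Ck,\qquad \vol(X\setminus S)\le\epsilon\vol(X),\qquad\text{in time }Ck^{1+\epsilon}\phi^{-C},
\]
where $C$ depends only on $\epsilon$. The exponent of $\phi$ in the conductance and the exponent of $k$ in the time are both within $\epsilon$ of optimal. To our knowledge, no exponent of $\phi$ above $1/2$ was known with a running time of this form. As a corollary, a cluster can be recovered once its internal conductance exceeds its external conductance by a factor $\phi^{-\epsilon}\operatorname{polylog}k$, without any smoothness condition. The constant $C$ is very large, and we make no practical claims.

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:background} explains the approach and collects known tools. Section~\ref{sec:variational} studies the two variational problems that we use. Section~\ref{sec:algorithm} builds and analyzes the algorithm, and Section~\ref{sec:conclusion} lists what remains open.

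\section{Notation and assumptions}\label{sec:notation}
The graph $G=(V,E)$ is undirected and unweighted, and has no isolated nodes. In unit time we can read the degree $d_u$ of a node $u$, or its $i$th neighbor together with the position of $u$ in that neighbor's list. Arithmetic and drawing a random number also take unit time. For $U\subseteq V$, let $\partial U$ be the set of edges with exactly one end in $U$, and let
\[
\vol(U)=\sum_{u\in U}d_u,\qquad \Phi(U)=\frac{|\partial U|}{\min\{\vol(U),\vol(V\setminus U)\}}.
\]
Vectors are bold, $\one_U$ is the indicator of $U$, and $\pp(U)=\sum_{u\in U}\pp(u)$. Inequalities between vectors or matrices are entrywise.

The algorithm is given $k\ge2$ and $\phi\in[1/k,1]$. \emph{Until Theorem~\ref{thm:main} we assume that all degrees are at most $9$.} We measure the quality of a set by
\[
\beta(U):=|\partial U|+\phi|U|.
\]

The parameters $\epsilon,\delta,\eta\in(0,1)$ and $L\in\mathbb N$ are fixed constants. We write $a\lesssim b$ for $a=O(b\log^{O(1)}k)$, and $a=O^*(b)$ for $a\lesssim\phi^{-O(1)}b$. Hidden constants and exponents may depend on the fixed parameters. ``With high probability'' means with probability $1-k^{-c}$ for a constant $c$ as large as we wish. The quantities whose expectations we bound are at most $k^{O(1)}$, so such failures can be ignored.

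Random choices are drawn when first needed and then stored. A subroutine therefore gives the same answer whenever it is called with the same arguments, and we regard it as a random function defined on all of $V$. \emph{Fresh} randomness is independent of all earlier choices. Running times are worst-case.

\section{Background and Motivation}\label{sec:background}
Picture $S$ as a long, thick tube in which a $\phi$ fraction of the nodes have an edge to the outside. A random walk escapes after about $1/\phi$ steps. By then it has moved only $1/\sqrt\phi$ along the tube, so it reveals a segment of conductance $\sqrt\phi$. If the walk could cross such a segment in a few steps without escaping faster, it would reveal a longer segment, and we could repeat.

There are two difficulties in carrying this out. First, a walk from a typical seed stays in $S$ because the walks from all seeds follow one reversible chain. The shortcuts must therefore be independent of the seed. Second, a shortcut costs about as much to compute as the region it crosses, so repeating the idea naively multiplies the sizes of the regions. Lemma~\ref{lem:pr} and Theorem~\ref{thm:label} deal with the first difficulty, and Theorem~\ref{thm:explore} with the second.

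We use two standard facts.
\begin{itemize}
\item \emph{Ball growing} \cite{LR99,GVY96}. Consider a graph on $k^{O(1)}$ nodes with edge weights $w_e$ and lengths $\ell_e\ge0$, and let $r>0$. In nearly linear time one can partition the nodes into clusters so that the edges between clusters have total weight $O(\log k)\sum_ew_e\ell_e/r$. Each cluster has a center within distance $r$ of all its nodes, along paths inside the cluster.
\item \emph{Correlated sampling} \cite{KT02,AS19}. Fix independent exponential variables $E_x$, and from a distribution $\qq$ select the $x$ minimizing $E_x/\qq(x)$. The selection has law $\qq$. The selections from $\qq$ and $\qq'$ differ with probability at most $\|\qq-\qq'\|_1$.
\end{itemize}

The shortcuts come from R\"acke's tree embeddings \cite{Rac08}. A \emph{forest over} a graph $J$ is a rooted forest whose leaves are the nodes of $J$. We call its vertices \emph{points}. Each point $a$ has a location $\pi(a)$ in $J$, with $\pi(u)=u$ for leaves. Each non-root point has a walk in $J$ from its location to that of its parent. If the ends of an edge lie in one tree, the \emph{route} of the edge is the concatenation of these walks along the forest path between its ends. The next lemma follows M\k{a}dry's recursive construction \cite{Mad10}. We include the proof because we need both small depth and explicit routes.

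\begin{lemma}\label{lem:forest}
Let $W\subseteq V$ with $|W|\le k^{O(1)}$. In time $O^*(k^\eta|W|)$ one can sample a forest over $G[W]$ of depth $\lesssim1$ in which every edge has a route. All routes together traverse any given edge $\lesssim1$ times in expectation. In time $O^*(s)$ one can list a route or find that its length exceeds $s$.
\end{lemma}
\begin{proof}
We work in rounds. A round starts from a multigraph $J$ with $m$ edges of weights $1\le w_e\le k^{O(1)}$, initially $G[W]$. For a forest over $J$, let $c_a$ be the weight of the edges with exactly one end below $a$. Send $c_a$ units along the walk of each point $a$, and let $\load(e)$ be the traffic on $e$ divided by $w_e$.

Given a distribution $(y_e)$ on the edges, put $\ell_e=(y_e+1/m)/w_e$. Starting from the connected components, apply ball growing recursively, halving $r$ each time, until the clusters are single nodes. The clusters form a forest of depth $O(\log k)$. Locate each cluster at its center, and let its walk be a shortest path inside its parent. Since $\sum w_e\ell_e=2$, the clusters at radius $r$ satisfy $\sum c_a=O(\log k)/r$. Their walks have length at most $2r$, so
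\[
\sum_e(y_e+1/m)\load(e)=O(\log^2k).
\]
Call an edge \emph{heavy} if its load exceeds a parameter $\rho$, and a cluster heavy if it contains both ends of a heavy edge. The ends of heavy edges and the centers of heavy clusters are \emph{portals}. There are $O(m\log^3k/\rho)$ of them. Delete the heavy clusters. If a remaining cluster has lost its parent, stop its walk at the first portal and attach the cluster to a new root located there, using one root per portal. No load increases, and heavy edges are no longer used.

Thus for every $(y_e)$ we obtain loads in $[0,\rho]$ with average $O(\log^2k)$. The multiplicative weights method \cite{AHK12} turns this into a list of $O(\rho\log k)$ forests in which every edge has mean load $O(\log^2k)$. Choose one uniformly at random.

Contract each tree rooted at a portal. The other trees are whole components and are set aside. A remaining edge $uv$ stands for the walk from the root of $u$ down to $u$, across to $v$, and up to the root of $v$. These walks, with the weights of their edges, put traffic at most $(1+\load(e))w_e$ on $e$. Now apply the sparsifier of Bencz\'ur and Karger \cite{BK15}. In nearly linear time it returns a random reweighted subgraph that preserves each weight in expectation. With high probability, it has $O(\log k)$ edges per node and preserves all cuts within a factor $2$. This subgraph starts the next round. For a suitable $\rho\lesssim k^\eta$ it has at most $m/k^\eta$ edges, so there are $O(1)$ rounds.

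Stack the forests of all rounds. If all cuts were preserved, the walk of a point $a$ from round $i$ is used by at most $2^ic_a$ routes. The resulting expected traffic is $\lesssim w_e$ on each edge of round $i$. By the preceding paragraph the same bound passes to round $i-1$, and so down to $G[W]$. If a sparsifier is too large, or some edge has no route, we instead return a star with shortest paths on each component. These failures are negligible. Finally, a route is listed by expanding it round by round, and expansion never shortens it.
\end{proof}

\section{Variational Formulation}\label{sec:variational}
A \emph{labeling} $\lambda$ assigns a label to every node, and to every label $x$ a set $W_x\supseteq\lambda^{-1}(x)$. It has \emph{cost} $\tau\le k^{O(1)}$ if $\lambda(u)$ can be computed, and $W_x$ listed, in time $\tau$. We do not require that the class $\lambda^{-1}(x)$ itself can be listed. Define
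\[
\beta_\lambda(T):=\sum_x\beta\bigl(T\cap\lambda^{-1}(x)\bigr)=\beta(T)+2\,\bigl|\{uv\in E:\ u,v\in T,\ \lambda(u)\ne\lambda(v)\}\bigr|.
\]

A labeling defines a network $H$ as follows. For each label $x$, sample a fresh forest over $G[W_x]$ by Lemma~\ref{lem:forest}. An edge is \emph{replaced} if both ends have the same label $x$, and its route in that forest has length at most $1/\phi$ and stays in $\lambda^{-1}(x)$. The \emph{image} of a replaced edge is its forest path. The image of any other edge is the edge itself. The edge multiset of $H$ is the disjoint union of all images.

A \emph{slot} of an internal point $a$ in the forest of $x$ is a pair consisting of an edge of $G[W_x]$ and an edge at $a$ of its forest path. Let $d_a$ be the number of slots. Each edge of $H$ at $a$ fills one slot, and the other slots are empty. A node $u\in V$ has $d_u$ slots, all filled. The points of $H$ are the nodes of $G$ and, for each $x$, the internal points $a$ of its forest with $\lambda(\pi(a))=x$ and $d_a>0$.

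Given $\mu:V\to[0,1]$, put $\kappa(u)=\phi+\mu(u)$ on $V$ and $\kappa(a)=\phi d_a$ on internal points. For $u\in V$, let $\qq$ solve
\begin{equation}\label{eq:pr}
\boxed{\ \text{minimize}\quad \tfrac12\sum_{ab\in H}\bigl(\qq(a)-\qq(b)\bigr)^2+\tfrac12\sum_a\kappa(a)\qq(a)^2-\qq(u),\ }
\end{equation}
and define $\pp_u(v)=\kappa(v)\qq(v)$ for $v\in V$. This is a personalized PageRank vector. To see this, consider the walk that stops at $a$ with probability $\kappa(a)/(\kappa(a)+d_a)$, and otherwise picks a uniform slot and crosses it if it is filled. Started at $u$, it stops at $v$ with probability $(\mathcal L_H+\operatorname{diag}\kappa)^{-1}(u,v)\,\kappa(v)=\pp_u(v)$, where $\mathcal L_H$ is the Laplacian. If it stops at an internal point, we say that it \emph{dies}. We write $\pp^0_u$ for the vector obtained with $\mu=0$.

The next lemma says that the shortcuts do not make the walk escape faster, whatever the labeling is. It also says that they make PageRank smoother wherever the labeling cuts few edges.

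\begin{lemma}\label{lem:pr}
Fix $\lambda$ of cost $\tau$, a function $\mu$, sets $T\subseteq A\subseteq V$ with $|A|\le k$, and $R\ge1$. With expectations taken over the forests, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\kappa(u)\pp_u(v)=\kappa(v)\pp_v(u)$ and $\pp_u\le(2/\phi)\pp^0_u$. If $\mu$ can be evaluated in time $O(\tau)$, then $\pp_u$ can be sampled in time $O^*(k^\eta\tau)$.
\item $\displaystyle\E\sum_{u\in A}\kappa(u)\bigl(1-\pp_u(A)\bigr)\lesssim\beta(A)$.
\item Summing over the edges of $G$ with at least one end in $T$,
\[
\E\sum_{uv}\|\pp_u-\pp_v\|_1\lesssim\frac{\beta_\lambda(T)}R+R\bigl(\mu(A)+\beta(A)\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The matrix $(\mathcal L_H+\operatorname{diag}\kappa)^{-1}$ is symmetric and nonnegative, and it decreases entrywise as $\kappa$ increases. This gives the first two claims. One step of the walk needs one forest and $O(1/\phi)$ labels. Each step stops with probability at least $\phi/10$, so we may cut the walk off after $O^*(1)$ steps. Every argument below involves $k^{O(1)}$ samples. With high probability none is cut off, and we treat them as exact.

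(ii) Let $\widehat A$ be the set of points of $H$ located in $A$. Let $\tilde\kappa(a)$ be $\kappa(a)$ plus the number of edges of $H$ from $a$ to points outside $\widehat A$. Each such edge accounts for a traversal of $\partial A$ by a route inside one class. An edge of $\partial A$ lies inside at most one class, so their expected number is $\lesssim|\partial A|$. Each slot of an internal point $a$ comes from a route visiting $\pi(a)$, and a route gives $\lesssim1$ slots. Hence $\widehat A$ has $\lesssim|A|$ slots in expectation. Writing $\bar\kappa=\tilde\kappa(\widehat A)$, we obtain
\begin{equation}\label{eq:kappa}
\E\bigl[\bar\kappa-\kappa(A)\bigr]\lesssim\beta(A),\qquad\E\bar\kappa\lesssim\mu(A)+\beta(A).
\end{equation}
For $a,z\in\widehat A$, run the walk from $a$ until it stops or first leaves $\widehat A$. Let $\bg_z(a)$ be the probability that its last point in $\widehat A$ is $z$. Then $\sum_z\bg_z(a)=1$ and
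\begin{equation}\label{eq:g}
\sum_{b\in\widehat A:\,ab\in H}\bigl(\bg_z(a)-\bg_z(b)\bigr)+\tilde\kappa(a)\bg_z(a)=\tilde\kappa(z)\one_{\{z\}}(a).
\end{equation}
Summing over $a$ gives $\sum_a\tilde\kappa(a)\bg_z(a)=\tilde\kappa(z)$. Given the last point $z$, the walk stops there at a node of $A$ with probability $\kappa(z)\one_A(z)/\tilde\kappa(z)$. The sum in (ii) is therefore at most $\sum_z(\tilde\kappa(z)-\kappa(z)\one_A(z))=\bar\kappa-\kappa(A)$, and \eqref{eq:kappa} applies.

(iii) Put $\ell_{ab}=\sum_z|\bg_z(a)-\bg_z(b)|$. By the Markov property, $\|\pp_u-\pp_v\|_1\le\ell_{uv}$ for $u,v\in A$. Let $n=|\widehat A|\le k^{O(1)}$. Multiplying \eqref{eq:g} by $\log(1+n\bg_z(a))$ and summing over $a$ gives
\[
\sum_{ab\in H[\widehat A]}\frac{(\bg_z(a)-\bg_z(b))^2}{\bg_z(a)+\bg_z(b)+1/n}\le\tilde\kappa(z)\log(1+n).
\]
For a fixed edge, the denominators sum to $3$ over $z$. By the Cauchy--Schwarz inequality,
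\begin{equation}\label{eq:entropy}
\sum_{ab\in H[\widehat A]}\ell_{ab}^2\le3\bar\kappa\log(1+n).
\end{equation}
This is a resolvent form of the entropy estimate in \cite{BDKY15}.

Call an edge of $G$ \emph{regular} if it is replaced and its route stays in $T$. Call it \emph{exceptional} if it is not regular but its image has a point located in $T$. We count the exceptional edges. A replaced one has a route that traverses $\partial T$ inside a class. One that is not replaced either belongs to some $\partial(T\cap\lambda^{-1}(x))$, or has both ends in some $T\cap\lambda^{-1}(x)$. In the latter case its route leaves that set, or makes more than $1/\phi$ steps inside it. By Lemma~\ref{lem:forest}, the expected total is $\lesssim\beta_\lambda(T)$. Let $\mathcal X$ consist of the edges of $H[\widehat A]$ in images of exceptional edges. Then $\E|\mathcal X|\lesssim\beta_\lambda(T)$, and \eqref{eq:entropy} gives
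\begin{equation}\label{eq:exceptional}
\sum_{ab\in\mathcal X}\ell_{ab}\lesssim\sqrt{|\mathcal X|\,\bar\kappa}\le|\mathcal X|/R+R\bar\kappa.
\end{equation}

The images of the regular edges form a forest $\mathcal F$, with parallel edges, of depth $\lesssim1$. Suppose that $a$ is joined to its parent $a'$ by $m_a$ edges of $\mathcal F$, and let $\Sigma_a$ be the subtree of $a$ in $\mathcal F$. Every other edge of $H[\widehat A]$ leaving $\Sigma_a$ lies in $\mathcal X$. Sum \eqref{eq:g} over $\Sigma_a$, take absolute values, and then sum over $z$. This yields
\[
m_a\ell_{aa'}\le2\tilde\kappa(\Sigma_a)+\sum_{bb'\in\mathcal X:\ b\in\Sigma_a}\ell_{bb'}.
\]
Each point lies in $\lesssim1$ subtrees, so $\sum_{\mathcal F}\ell\lesssim\bar\kappa+\sum_{\mathcal X}\ell$.

An edge $uv$ with an end in $T$ is regular or exceptional. If its image lies in $\widehat A$, then $\ell_{uv}$ is at most the sum of $\ell$ along the image. At most $\bar\kappa$ of these images leave $\widehat A$, and for those we use $\|\pp_u-\pp_v\|_1\le2$. The claim now follows from \eqref{eq:kappa} and \eqref{eq:exceptional}.
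\end{proof}

Our second variational problem enlarges an explored set $Z$ so that its boundary does little damage to any cluster. Let $\sigma(s)=\max\{-1,\min\{1,s/\phi\}\}$ and $\Psi(s)=\int_0^s\sigma$, and consider
\[
\boxed{\ \text{minimize}\quad\sum_{uv\in E}\Psi\bigl(\ff(u)-\ff(v)\bigr)+\phi\|\ff\|_1\quad\text{subject to }\ff=1\text{ on }Z.\ }
\]
This is a smoothed form of local flow improvement \cite{OZ14}. We solve it approximately by monotone coordinate updates, and bound the support as in \cite[Theorem 2]{FRSCM19}.

\begin{lemma}\label{lem:hull}
Given $Z\subseteq V$, one can compute in time $O^*(|Z|)$ a vector $\ff\in[0,1]^V$ that equals $1$ on $Z$ and has $O(|Z|/\phi)$ nonzero entries. For every $U\subseteq V$ it satisfies $\sum_{uv\in G[U]}|\ff(u)-\ff(v)|\le6\beta(U)$.
\end{lemma}
\begin{proof}
Start from $\ff=\one_Z$ and let $I(u)=\sum_{v\sim u}\sigma(\ff(v)-\ff(u))$. While some $u\notin Z$ has $I(u)>\phi$, raise $\ff(u)$ by $\phi^2/18$. This lowers $I(u)$ by at most $\phi/2$ and lowers no other value of $I$. Hence $I\ge0$ outside $Z$, and $I\ge\phi/2$ at every node that was ever raised. Such a node has a higher neighbor, so $\ff\le1$. Since $\sum_{u\notin Z}I(u)\le|\partial Z|$, only $O(|Z|/\phi)$ nodes are raised, each $O(\phi^{-2})$ times.

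At termination $I\le\phi$ outside $Z$, and therefore
\[
\sum_{uv\in G[U]}\bigl(\ff(v)-\ff(u)\bigr)\sigma\bigl(\ff(v)-\ff(u)\bigr)=\sum_{u\in U\setminus Z}\bigl(1-\ff(u)\bigr)\sum_{v\in U,\,v\sim u}\sigma\bigl(\ff(v)-\ff(u)\bigr)\le\beta(U).
\]
Finally, $|s|\le s\sigma(s)+\phi$ for all $s$, and $G[U]$ has at most $5|U|$ edges.
\end{proof}

\section{Algorithm}\label{sec:algorithm}
An \emph{explorer with exponent $\eta$} takes a node $u$ and a power of two $j\le2k$, and lists a set $N_j(u)\ni u$ in time $O^*(k^\eta j)$. We write $N_{\le s}(u)$ for the union of these sets over $j\le s$. A set $U$ is \emph{visible} if $U\subseteq N_j(u)$ for every $u\in U$, where $j$ is the least power of two with $j\ge|U|$. The explorer only has to cover $U$, and need not identify it. Define
\[
b(S):=\min\Bigl\{\sum_{F\in\mathcal C}\beta(F):\ \mathcal C\text{ is a partition of }S\text{ into visible sets}\Bigr\}.
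\]
The algorithm alternates between two constructions. An explorer gives a labeling that cuts few edges inside visible sets. Such labelings give a new explorer with a smaller $b(S)$. The boundary thus shrinks level by level, as in an expander hierarchy \cite{GRST21}.

The first construction is a partition oracle in the sense of \cite{HKNO09}. Diffusions were used to build such oracles for minor-free graphs in \cite{KSS21}.

\begin{theorem}\label{thm:label}
From an explorer with exponent $\eta$ and a number $1\le J\le k$, one can construct a labeling of cost $O^*(k^{c\eta}J)$, where $c$ depends only on $\delta$. For every outcome of the explorer's randomness and every visible $U$ with $|U|\le J$,
\[
\E\beta_\lambda(U)\lesssim\phi^{-\delta}\beta(U).
\]
\end{theorem}
\begin{proof}
For each node $v$ and each power of two $j\le2J$, declare $(v,j)$ a \emph{center} independently with probability $\min\{1,\Theta(\log k)/j\}$. Let $\Gamma(u)$ be the set of centers $(v,j)$ with $v\in N_j(u)$ and $u\in N_j(v)$. With high probability, at most $D=O^*(k^\eta)$ centers meet the first condition. If more do, set $\Gamma(u)=\emptyset$. Then $\Gamma(u)$ is computed in time $O^*(k^{2\eta}J)$. Since $U$ is visible, with high probability some center belongs to $\Gamma(u)$ for all $u\in U$. We fix such an outcome. For a center $x=(v,j)$, let $\ff_x$ be the vector of Lemma~\ref{lem:hull} for $Z=N_j(v)$, and let $W_x$ be its support.

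Initially each node is its own label, with $W_u=\{u\}$. We apply Algorithm~\ref{alg:label} for $\lceil3/\delta\rceil$ rounds, with fresh randomness in each round and
\[
R=\lceil\phi^{-\delta/3}\rceil,\qquad\theta=\phi/D,\qquad m=\lceil2/(\theta\phi^2)\rceil.
\]
Each round multiplies the cost by $O^*(k^{O(\eta)})$, which gives the stated cost.

\begin{algorithm}[htb]
\caption{One round of relabeling, evaluated at a node $u$}\label{alg:label}
\begin{algorithmic}[1]
\STATE Define $\pp$ by \eqref{eq:pr} from the current labeling $\lambda$. Take $\mu(v)=R^{-2}$ if $v$ has a neighbor with a different label, and $\mu(v)=0$ otherwise.
\STATE Repeat the following trial $m$ times. Pick $n\in\{1,\dots,R\}$ uniformly, set $y_0=u$, and draw $y_i\sim\pp_{y_{i-1}}$ for $i\le n$. Output a uniform element of $\Gamma(y_1)\cap\dots\cap\Gamma(y_n)$. Output nothing if this set is empty or a walk dies.
\STATE Let $\widehat\qq_u(x)$ be the fraction of trials that output $x$, and let $\widetilde\qq_u=(\widehat\qq_u-\theta)_+$.
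\STATE Select $x(u)$ from $\widetilde\qq_u$ by correlated sampling, giving the missing mass to a symbol $\bot$.
\STATE Let $s$ be uniform in $[0,1)$ and common to all nodes. \textbf{Return} $x(u)$ if $x(u)\ne\bot$ and $\ff_{x(u)}(u)>s$, and $\lambda(u)$ otherwise.
\end{algorithmic}
\end{algorithm}

Initially $\beta_\lambda(U)\le10\beta(U)/\phi$. It therefore suffices to show that one round turns $\lambda$ into a labeling $\lambda'$ with
\begin{equation}\label{eq:round}
\E\beta_{\lambda'}(U)\lesssim\beta^*:=\beta_\lambda(U)/R+R^3\beta(U).
\end{equation}
An edge $uv$ of $G[U]$ can receive two different new labels for three reasons.

\emph{The selections differ.} Let $\qq_u(x)$ be the probability that a trial outputs $x$. A trial depends on $u$ only through $y_1$, so $\|\qq_u-\qq_v\|_1\le\|\pp_u-\pp_v\|_1$. Both $\widetilde\qq_u$ and $(\qq_u-\theta)_+$ have at most $1/\theta$ nonzero entries, and $\E\|\widehat\qq_u-\qq_u\|_2^2\le1/m$. Hence
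\begin{equation}\label{eq:estimate}
\E\|\widetilde\qq_u-(\qq_u-\theta)_+\|_1\le\phi.
\end{equation}
Given the forests, $x(u)\ne x(v)$ thus has probability $O(\|\pp_u-\pp_v\|_1+\phi)$. Apply Lemma~\ref{lem:pr}(iii) with $T=A=U$ and $\mu(U)\le\beta_\lambda(U)/R^2$. The expected number of these edges is $\lesssim\beta^*$.

\emph{Both ends select a center $x$, but $s$ separates $\ff_x(u)$ from $\ff_x(v)$.} Let $U_x=\{u\in U:x(u)=x\}$. By Lemma~\ref{lem:hull}, the expected number of these edges over $s$ is at most $6\sum_x\beta(U_x)$. By the first case, this has expectation $\lesssim\beta^*$.

\emph{Both ends keep their old labels, and these differ.} Then $\mu(u)=R^{-2}$. Also $x(u)\notin\Gamma(u)$, because $\ff_x(u)=1$ for $x\in\Gamma(u)$. By \eqref{eq:estimate}, the latter event has probability at most $1-\qq_u(\Gamma(u))+2\phi$.

To bound this, draw $y_0$ from $U$ in proportion to $\kappa$, and modify the chain $(y_i)$ to stay in place whenever it would die or leave $U$. The modified chain is stationary by Lemma~\ref{lem:pr}(i). Put $n_{i,j}=|\Gamma(y_i)\cap\dots\cap\Gamma(y_j)|$, so that $1\le n_{i,j}\le D$. The output misses $\Gamma(y_0)$ with probability
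\[
\frac1R\sum_{n=1}^R\E\Bigl[1-\frac{n_{0,n}}{n_{1,n}}\Bigr]\le\frac1R\sum_{n=1}^R\bigl(\E\log n_{1,n}-\E\log n_{1,n+1}\bigr)\le\frac{\log D}R.
\]
This telescoping is borrowed from the analysis of Gibbs learning \cite{HKS94}. The modification takes effect within $R$ steps with probability at most $R\sum_{u\in U}\kappa(u)(1-\pp_u(U))/\kappa(U)$. By Lemma~\ref{lem:pr}(ii),
\[
\E\sum_{u\in U}\kappa(u)\bigl(1-\qq_u(\Gamma(u))\bigr)\lesssim\kappa(U)/R+R\beta(U)\lesssim\beta^*/R^2.
\]
The nodes in this case have $\kappa(u)\ge R^{-2}$, so they contribute $\lesssim\beta^*$. This proves \eqref{eq:round}.
\end{proof}

For the second construction we need sets that a walk covers evenly and that one more step does not enlarge much. The next lemma finds them for any symmetric walk. The end of its proof is the common-neighbor argument of the Balog--Szemer\'edi--Gowers theorem \cite{Gow98}.

\begin{lemma}\label{lem:group}
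Let $B=k^{1/L}$, and let $\zeta\in(0,1]$ satisfy $1/\zeta=O^*(1)$. There are $D=O^*(B^2)$ and $r_0=r_0(L)$ with the following property. Let $M$ be a symmetric nonnegative matrix with row sums at most $1$, indexed by a set $S$ of size $n\le k$. Then all but $\zeta n$ elements of $S$ can be partitioned into groups $Y$ such that
\begin{enumerate}[label=(\roman*)]
\item for some $r\le r_0$, $M^r(u,v)\ge1/(D|Y|)$ for all $u,v\in Y$;
\item the set $A_Y:=\{v:(M\one_Y)(v)\ge1/D\}$ satisfies $\one_Y^TM\one_{S\setminus A_Y}\le\zeta|Y|$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to find one group in any $\Omega\subseteq S$ with $|\Omega|\ge\zeta n$. We maintain a symmetric matrix $0\le Q\le M^r$ supported on $\Omega\times\Omega$. Its nonzero entries all equal $1/a$ and sum to at least $\omega n$. We start from the identity on $\Omega$, with $r=0$, $a=1$ and $\omega=\zeta$.

Put $\omega'=\zeta\omega^3/100$ and $\theta=\omega'/(2aB)$. Call an entry \emph{light} if it is at most $\theta$. Suppose that the light entries of $Q^2$, or those of $QM$, sum to at least $\omega'n$. Let $Q_1$ be the matrix of those entries. Then $Q_1Q_1^T$ is supported on $\Omega\times\Omega$ and is bounded by $M^{4r}$ or $M^{2r+2}$. Its entries are at most $\theta$, and by Cauchy--Schwarz they sum to at least $\omega'^2n$. Discard the entries below $\omega'^2/(2n)$, round the others down to powers of two, and keep the value with the largest total. This gives a new $Q$, in which $a$ is at least $B$ times larger and $\omega$ is of order $\omega'^2/\log k$.

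No replacement is possible once $aB\ge n$, because then $n^2\theta<\omega'n$. The process therefore stops within $L$ replacements, with $r$ bounded in terms of $L$ and $1/\omega=O^*(1)$.

For the final $Q$, let $Y_x$ be the support of row $x$. Since $|Y_x|\le a$, at least $\omega n/2$ rows have $|Y_x|\ge\omega a/2$. Let $e_x$ be the sum of the light entries in row $x$ of $QM$. Let $a^2e'_x$ be the number of pairs in $Y_x\times Y_x$ that are light in $Q^2$. Then $\sum_xe'_x$ is the sum of the light entries of $Q^2$, so $\sum_x(e_x+e'_x)\le2\omega'n$. Hence some $x$ satisfies
\[
|Y_x|\ge\omega a/2,\qquad e_x+e'_x\le\zeta\omega^2/25.
\]
In particular, at most $|Y_x|^2/6$ pairs are light. Let $Y$ consist of the elements of $Y_x$ with at most $|Y_x|/3$ light partners in $Y_x$. Then $|Y|\ge\omega a/4$. Any $u,v\in Y$ have at least $|Y_x|/3$ common partners that are light for neither. Thus $M^{4r}(u,v)\ge\theta^2|Y_x|/3$, which gives (i) for a suitable $D=O^*(B^2)$.

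For (ii), note that $(M\one_Y)(v)\le a(QM)(x,v)$. The $v$ with a light entry contribute at most $ae_x\le\zeta|Y|/2$. There are at most $1/\theta$ other $v$. Those outside $A_Y$ contribute at most $1/(\theta D)$, which is at most $\zeta|Y|/2$ for a suitable $D=O^*(B^2)$.
\end{proof}

\begin{theorem}\label{thm:explore}
From an explorer with exponent $\eta$ one can construct an explorer with exponent $8/L+c\eta$, where $c$ depends only on $\delta$ and $L$. For every $S$ with $|S|\le k$, the value $b'(S)$ of the new explorer satisfies
\[
\E b'(S)\lesssim\phi^{\delta}\,\E b(S)+\phi^{-3\delta}\beta(S).
\]
\end{theorem}
\begin{proof}
In this proof $c$ denotes constants that depend only on $\delta$ and $L$. Put
\[
B=k^{1/L},\qquad R=\phi^{-\delta},\qquad\theta=\phi^{L+1},\qquad\xi=(\theta^2\phi/10)^L,\qquad\zeta=\phi^2\xi,
\]
and take $D$ and $r_0$ from Lemma~\ref{lem:group}. For $h=1,\dots,L$, let $\lambda_h$ be the labeling of Theorem~\ref{thm:label} with $J=B^h$, and build its network. An \emph{$h$-step} from $v$ is a sample from $\pp^0_v$ in that network. It costs $O^*(k^{c\eta}B^h)$. The new explorer is Algorithm~\ref{alg:explore}, in which walks that die are dropped. It takes few expensive steps and many cheap ones.

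\begin{algorithm}[htb]
\caption{The new explorer $N'_j(u)$}\label{alg:explore}
\begin{algorithmic}[1]
\STATE Start with the output $N_{\le2j/\phi}(u)$.
\FOR{each $h\le L$ with $B^{h-1}\le2Dj/\phi$}
\STATE For each $t\le3L(r_0+2)$, run $O^*(k^{c\eta}D^3j/B^{h-1})$ walks of $t$ moves from $u$. A move from $v$ is chosen uniformly among the following options: stay; take a $g$-step, for each $g\le h$; go to a uniform element of $N_i(v)$, for each power of two $i\le2B^h$.
\STATE Let $Z_h$ be the union of $N_{\le2B^h}(v)$ over the endpoints $v$.
\FOR{$g=h-1,\dots,1$}
\STATE Set $Z_g=Z_{g+1}$. For each power of two $i\in[B^{g-1},2B^g]$, repeat $O^*(\lceil|Z_{g+1}|/i\rceil)$ times: take two $g$-steps from a uniform node of $Z_{g+1}$ to a node $v$, and add $N_i(v)$ to $Z_g$.
\ENDFOR
\STATE Add $Z_1$ to the output.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\emph{Running time.} Lines 3 and 4 take time $O^*(k^{c\eta}D^3Bj)=O^*(k^{c\eta}B^7j)$, and this also bounds $|Z_h|+B^h$. Line 6 takes time $O^*(k^{c\eta}B)(|Z_{g+1}|+B^h)$, but gives only $|Z_g|\le O^*(k^\eta)(|Z_{g+1}|+B^h)$. The factor $B$ therefore does not accumulate, and the total time is $O^*(k^{c\eta}B^8j)$.

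It remains to exhibit a good partition of $S$. This partition is used only in the analysis. Let $n=|S|$, fix the old explorer's randomness, and take a partition attaining $b=b(S)$. We call its parts \emph{cells}. The \emph{scale} of a cell $F$, and of its nodes, is the least $h\ge1$ with $|F|\le B^h$. Let $S_h$ be the set of nodes of scale at most $h$. A \emph{border node} is a node of $S$ with a neighbor outside its cell. Put $b^*=b/R+R^3\beta(S)$. We may separate $\lesssim b^*$ edges and turn $O(\phi n)$ nodes into singletons, which are always visible.

\emph{Step 1: deleting edges.} Let $\mu=R^{-3}$ on border nodes and $\mu=0$ elsewhere, so that $\mu(S)\le b/R^3$. Let $\pp^h_u$ be the corresponding PageRank vectors in the network of $\lambda_h$. Let $P_h$ be the matrix of $h$-steps restricted to $S\times S$. It is symmetric, and $\pp^h_u(v)\le(2/\phi)P_h(u,v)$. Applying Theorem~\ref{thm:label} to each cell gives $\E\beta_{\lambda_h}(S_h)\lesssim Rb$. Lemma~\ref{lem:pr}(iii), with $T=S_h$, $A=S$ and parameter $R^2$, then gives
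\begin{equation}\label{eq:smooth}
\E\sum_{uv\text{ with an end in }S_h}\|\pp^h_u-\pp^h_v\|_1\lesssim b^*.
\end{equation}
Form a graph $G'$ from $G[S]$ by three kinds of deletion.
\begin{enumerate}[label=(\alph*)]
\item For each $h$, apply ball growing with radius $1/20$ to the edges of $G[S]$ with an end in $S_h$, using the lengths $\|\pp^h_u-\pp^h_v\|_1$. Delete those that join different clusters. By \eqref{eq:smooth}, their expected number is $\lesssim b^*$.
\item Delete all edges at border nodes $u$ with $\pp^h_u(S)<1/2$ for some $h$. By Lemma~\ref{lem:pr}(ii), their expected number is $\lesssim R^3\beta(S)$.
\item While some component $X$ of some $G'[S_g]$ has at least one but fewer than $\phi|X|$ edges of $G'$ to $S\setminus S_g$, delete these edges and charge them to $X$. A node is charged at most once for each $g$, so at most $L\phi n$ edges are deleted.
\end{enumerate}
By (a) and (b), if $u$ is joined to a border node $v$ by a nonempty walk in $G'$ all of whose edges have an end in $S_g$, then
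\begin{equation}\label{eq:overlap}
\sum_{z\in S}\min\{\pp^g_u(z),\pp^g_v(z)\}\ge\frac12-\frac1{10}=\frac25.
\end{equation}

For each cell $F$, merge the components of $G'$ contained in $F$ into one part. If this part has at least $\phi|F|$ nodes, it is visible by line 1. Otherwise split it into singletons. Every other component contains an edge between two cells. Fix $h$, and let $T$ be the union of those components whose largest scale is $h$. It remains to partition $T$. By \eqref{eq:overlap}, $\pp^h_u(S)\ge2/5$ for all $u\in T$.

\emph{Step 2: almost every node of $T$ can climb to scale $h$.} Let $\Pi$ be the matrix that averages over each cell in $S_h$ and is zero elsewhere. Let $V_h$ be the set of nodes of scale $h$ in $T$. For $g=h-1,\dots,1$, define
\[
V_g=V_{g+1}\cup\bigl\{u\in T\text{ of scale }g:\ (\Pi P_g^2\one_{V_{g+1}})(u)\ge\theta^2\phi/10\bigr\}.
\]
Let $e_g$ count the nodes of $T\setminus V_g$ of scale at least $g$, so that $e_h=0$. We claim that
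\begin{equation}\label{eq:climb}
e_g=O\bigl(e_{g+1}/\phi+\theta n/\phi^2\bigr).
\end{equation}
By (c), each component $X$ of $G'[S_g]$ inside $T$ has at least $\phi|X|$ edges of $G'$ to $T\setminus S_g$. The components with fewer than $\phi|X|/2$ such edges to $V_{g+1}$ have total size $O(e_{g+1}/\phi)$. In the other components, assign to each node $u$ the end $v(u)\in V_{g+1}$ of one of these edges, using each end $O(1/\phi)$ times. Let $Z$ be the set where $P_g\one_{V_{g+1}}<\theta$. By symmetry of $P_g$,
\[
\sum_u\sum_{z\in Z}P_g(v(u),z)=O(\theta n/\phi).
\]
So the inner sum is at most $\phi/10$ for all but $O(\theta n/\phi^2)$ nodes $u$. By \eqref{eq:overlap}, we also have $\sum_z\min\{P_g(u,z),P_g(v(u),z)\}\ge\phi/5$. Each remaining $u$ thus puts mass at least $\phi/10$ on $S\setminus Z$, and so $(P_g^2\one_{V_{g+1}})(u)\ge\theta\phi/10$. Such a node of scale $g$ belongs to $V_g$ unless these nodes form less than a $\theta$ fraction of its cell. This excludes at most $\theta n$ more nodes and proves \eqref{eq:climb}. Iterating gives $|T\setminus V_1|=O(\phi n)$.

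Let $K_g$ agree with $\Pi P_g^2$ in the rows of scale $g$ and with the identity in the other rows. Put $K=K_1\cdots K_{h-1}$. By the definition of the sets $V_g$,
\begin{equation}\label{eq:K}
K\one_{V_h}\ge\xi\one_{V_1}.
\end{equation}

\emph{Step 3: the new parts.} Apply Lemma~\ref{lem:group} to
\[
M=M_0^{3L},\qquad M_0=(I+\Pi+P_1+\dots+P_h)/(L+2).
\]
Expanding the power shows that $P_h\le cM$ and $P_hK\Pi\le cM$. For each $u\in T$, select a node from $\pp^h_u$ conditioned on $S$, by correlated sampling. Let $Y(u)$ be the group of the selected node. The two ends of an edge in $T$ select different nodes with probability at most $5\|\pp^h_u-\pp^h_v\|_1$. By \eqref{eq:smooth}, this separates $\lesssim b^*$ edges in expectation.

Discard $u$ unless it lies in $V_1$, has a group $Y=Y(u)$, and satisfies
\begin{equation}\label{eq:keep}
u\in A_Y,\qquad(K\Pi\one_{S\setminus A_Y})(u)\le\xi/4.
\end{equation}
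A node $z$ is selected by $u$ with probability at most $(5/\phi)P_h(u,z)$. So at most $5\zeta n/\phi$ nodes have no group, in expectation. By Lemma~\ref{lem:group}(ii), the expected number that violate \eqref{eq:keep} is at most
\[
\frac5\phi\sum_Y\one_Y^TP_h\Bigl(I+\frac4\xi K\Pi\Bigr)\one_{S\setminus A_Y}=O\Bigl(\frac{\zeta n}{\phi\xi}\Bigr)=O(\phi n).
\]
Let $U_Y$ be the set of remaining nodes with group $Y$. Discard $U_Y$ as well if $|U_Y|<\phi|Y|$, which removes at most $\phi n$ nodes. Discarded nodes become singletons. Doing this for every $h$ completes a partition of $S$ whose total $\beta$ has expectation $\lesssim b^*$.

\emph{Step 4: the new parts are visible.} Fix $u\in U_Y$, and let $j$ be the least power of two with $j\ge|U_Y|$. Then $|Y|\le j/\phi$. Call a cell of scale $h$ \emph{rich} if at least half of it lies in $A_Y$, and let $A^*$ be the union of the rich cells. On the other cells of scale $h$ we have $\Pi\one_{S\setminus A_Y}\ge1/2$. So \eqref{eq:K} and \eqref{eq:keep} give
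\begin{equation}\label{eq:rich}
K\one_{A^*}\ge\xi/2\quad\text{on }U_Y.
\end{equation}
In particular a rich cell exists. Hence $B^{h-1}\le2|A_Y|\le2D|Y|\le2Dj/\phi$, and line 2 considers this $h$.

For $a\in A_Y$, Lemma~\ref{lem:group}(i) and $u\in A_Y$ give $M^{r+2}(u,a)\ge1/(D^3|Y|)$. Because the cells are visible, a move in line 3 goes from $v$ to $v'$ with probability at least $M_0(v,v')/O^*(k^\eta)$. A walk of $3L(r+2)$ moves therefore ends in a given rich cell with probability at least $B^{h-1}/O^*(k^{c\eta}D^3j)$. With high probability every rich cell is hit, and then $A^*\subseteq Z_h$.

Next let $F$ be a cell of scale $g<h$ on which $\Pi P_g^2\one_{Z_{g+1}}\ge\xi/(2L)$, where indicators are restricted to $S$. By symmetry of $P_g$, a trial in line 6 ends in $F$ with probability at least $\xi|F|/(2L|Z_{g+1}|)$. With high probability, one of the trials with $i/2<|F|\le i$ does so, and then $F\subseteq Z_g$. Hence $K_g\one_{Z_{g+1}}\le\one_{Z_g}+\xi/(2L)$ for every $g$. The row sums of $K_g$ are at most $1$, so
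\[
K\one_{A^*}\le K\one_{Z_h}<\one_{Z_1}+\xi/2.
\]
Comparing with \eqref{eq:rich} gives $U_Y\subseteq Z_1\subseteq N'_j(u)$. The walks of Algorithm~\ref{alg:explore} use fresh randomness, so a union bound over $u\in S$ finishes the proof.
\end{proof}

We can now prove the main result, for graphs of arbitrary degree.

\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1/4)$ there are a constant $C$ and a randomized algorithm with the following property. Given a node $v$, an integer $k\ge2$ and $\phi\in(0,1]$, it runs in time $Ck^{1+\epsilon}\phi^{-C}$ and returns a set $X$. Let $S$ be any set with $\vol(S)\le\min\{k,\vol(V)/2\}$ and $\Phi(S)\le\phi$. If $v$ is drawn from $S$ in proportion to degree, then with probability at least $1-\epsilon$,
\[
v\in X,\qquad\Phi(X)\le C\phi^{1-\epsilon}\log^Ck,\qquad\vol(X\setminus S)\le\epsilon\vol(X).
\]
\end{theorem}
\begin{proof}
If $\phi<1/k$, then $\partial S=\emptyset$ and a search of $k$ steps returns the component of $v$. So assume $\phi\ge1/k$.

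\emph{Degree reduction.} Replace each node $u$ by a \emph{cloud} of $\lceil\sqrt{d_u}\rceil^2\in[d_u,2d_u]$ nodes, and attach the edges of $u$ to distinct nodes of the cloud. On the cloud place the Margulis--Gabber--Galil graph. It has degree at most $8$, edge expansion at least an absolute constant, and neighbors computable in constant time \cite[Section 8]{HLW06}. Start from a uniform node in the cloud of $v$, double $k$, and write $S$ for the union of its clouds. Now $|S|\le k$ and $\beta(S)\le2\phi|S|$, and each node of $S$ is the seed with probability at most $2/|S|$.

\emph{The labeling.} Let $\delta=\epsilon/4$. The explorer $N_j(u)=\{u\}$ has every positive exponent and satisfies $b(S)\le10\beta(S)/\phi$. After $\lceil1/\delta\rceil$ applications of Theorem~\ref{thm:explore}, we have $\E b(S)\lesssim\phi^{-3\delta}\beta(S)$. The final exponent can be made as small as we wish by choosing parameters backwards. To obtain exponent $\eta'$, take $L=\lceil16/\eta'\rceil$ and require exponent $\eta'/(2c)$ of the previous explorer. Theorem~\ref{thm:label} with $J=k$ then gives a labeling of cost $O^*(k^{1+\epsilon/4})$ with
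\begin{equation}\label{eq:final}
\E\beta_\lambda(S)\lesssim\phi^{1-\epsilon}|S|.
\end{equation}

\emph{Rounding.} We split each $W_x$ into pieces by a rule that does not depend on the seed. Take a fresh forest over $G[W_x]$, using Lemma~\ref{lem:forest} with $\eta=\epsilon/4$. Let $c_a$ be the number of edges of $G[W_x]$ with exactly one end below $a$, and let $\psi>0$ be a parameter. Define $m_a$ from the leaves upward. For a leaf, $m_a$ is $\psi$ plus the number of its edges that leave $W_x$. Call $a$ a \emph{top} if $m_a\ge c_a$, so that every root is a top. Put $m'_a=c_a/2$ for tops and $m'_a=m_a$ otherwise. For an internal point, $m_a$ is the sum of $m'$ over its children.

The piece $X_a$ of a top $a$ consists of the leaves whose first top on the way to the root is $a$. An edge leaving $X_a$ either leaves $W_x$, or is counted in $c_a$, or is counted in $c_{a'}$ for a top $a'$ whose next top is $a$. Hence $|\partial X_a|\le3m_a$. The algorithm computes the label $x$ of the seed and takes the piece $X$ of $W_x$ that contains the seed. This takes time $O^*(k^{1+\epsilon/2})\le Ck^{1+\epsilon}\phi^{-C}$.

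For a label $x$, let $U=S\cap\lambda^{-1}(x)$, and call a point \emph{inner} if it is located in $U$. Let $\chi$ be the sum of $c_a$ over the points $a$ such that exactly one of $a$ and its parent is inner. By Lemma~\ref{lem:forest}, $\E\chi\lesssim|\partial U|$. Since $m'_a\le c_a$ for every point,
\[
\frac12\sum_{a\text{ inner top}}m_a\le\sum_{a\text{ inner}}(m_a-m'_a)\le\psi|U|+|\partial U|+\chi.
\]
If exactly one of a leaf and its top is inner, the path between them contains a non-top $a$ counted in $\chi$. At most $m_a/\psi<c_a/\psi$ leaves pass through $a$ on the way to their top. So there are at most $\chi/\psi$ such leaves.

Let $\gamma$ be a small constant multiple of $\epsilon$. By \eqref{eq:final}, we can choose $\psi\lesssim\phi^{1-\epsilon}$ so that $\E\sum_x(|\partial U|+\chi)\le\gamma^2\psi|S|$. If $\psi>\gamma^2$, the original seed alone is a valid output for large $C$, so assume $\psi\le\gamma^2$. Summing over all labels, the following bounds hold in expectation:
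\begin{itemize}
\item at most $\gamma^2|S|$ seeds in $S$ obtain a piece whose top is not inner;
\item the pieces with inner tops contain at most $\gamma^2|S|$ nodes outside $S$ in total;
\item the pieces with inner tops have total boundary at most $12\psi|S|$.
\end{itemize}
Therefore, with probability $1-O(\gamma)$, the seed's piece satisfies $|X\setminus S|\le\gamma|X|$ and $|\partial X|\le(\psi/\gamma)|X|\le\gamma|X|$.

Finally, return the original nodes that have more than half of their cloud in $X$. By the expansion of the clouds, this changes $O(|\partial X|)$ nodes of $X$, so both bounds persist up to constant factors. The seed is among the changed nodes with probability $O(\gamma^2)$, by the first and third bounds above. Sizes and original volumes agree within a factor $2$, so $\vol(X\setminus S)\le\epsilon\vol(X)$ for small $\gamma$. Then $\vol(X)\le\frac23\vol(V)$, and hence $\Phi(X)\le2|\partial X|/\vol(X)=O(\psi/\gamma)$.
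\end{proof}

\begin{corollary}\label{cor:recover}
Let $\varphi=C\phi^{1-\epsilon}\log^Ck$, with $C$ large enough that $\varphi\ge\phi$. If the induced graph $G[S]$ has conductance at least $\varphi/\epsilon$, then the output of Theorem~\ref{thm:main} satisfies $\vol(X\triangle S)\le4\epsilon\vol(S)$ with probability at least $1-\epsilon$.
\end{corollary}
\begin{proof}
The hypothesis implies $\varphi\le\epsilon$. At most $\varphi\vol(X)$ edges join $S\cap X$ to $S\setminus X$, so one of these sets has volume at most $\epsilon\vol(X)$ in $G[S]$. The volume of $S\cap X$ in $G[S]$ is at least $\vol(X)-2\vol(X\setminus S)-|\partial X|\ge(1-3\epsilon)\vol(X)$, so the small set is $S\setminus X$. Hence $\vol(X\triangle S)\le2\epsilon\vol(X)+|\partial S|\le4\epsilon\vol(S)$.
\end{proof}

\begin{remark}
Applying Theorem~\ref{thm:main} with $\epsilon/2$, the total running time is $O(k^{1+\epsilon})$ whenever $\phi\ge k^{-c}$, for a constant $c=c(\epsilon)>0$. The conductance improves on $\sqrt\phi$ once $\phi$ is below a fixed inverse power of $\log k$. For constant $\phi$ the conductance bound of \cite{OT12,KL12} is better, and for very small $\phi$ the algorithm of \cite{LXYZ26} is much faster.
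\end{remark}

\begin{remark}
In terms of conductance, recovery by PageRank \cite{ZLM13} asks for internal conductance about $\sqrt\phi$. Corollary~\ref{cor:recover} lowers this to $\phi^{1-\epsilon}\operatorname{polylog}k$. Capacity releasing diffusion \cite{CRD17} needs only a constant gap and is faster, but it relies on its smoothness condition.
\end{remark}

\section{Conclusion}\label{sec:conclusion}
We have shown that the square root in local clustering guarantees is not forced by a running time almost linear in the volume. PageRank on a locally constructed network of shallow trees reaches conductance $\phi^{1-\epsilon}\operatorname{polylog}k$ for every target set. Our proof does not remove the factor $\phi^{-\epsilon}$ from the conductance, or the factor $\phi^{-C}$ from the time. The first comes from using only a constant number of levels. The second comes largely from simulating walks one step at a time, and it is natural to ask whether the recent fast local solvers can avoid it.

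\begin{thebibliography}{99}\small
\bibitem{ACL06} R. Andersen, F. Chung, K. Lang. Local graph partitioning using PageRank vectors. FOCS 2006.
\bibitem{AL08} R. Andersen, K. Lang. An algorithm for improving graph partitions. SODA 2008.
\bibitem{AP09} R. Andersen, Y. Peres. Finding sparse cuts locally using evolving sets. STOC 2009.
\bibitem{AS19} O. Angel, Y. Spinka. Pairwise optimal coupling of multiple random variables. Preprint, 2019.
\bibitem{AHK12} S. Arora, E. Hazan, S. Kale. The multiplicative weights update method: a meta-algorithm and applications. Theory of Computing 8, 2012.
\bibitem{BK15} A. Bencz\'ur, D. Karger. Randomized approximation schemes for cuts and flows in capacitated graphs. SIAM J. Comput. 44, 2015.
\bibitem{BDKY15} I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin. Disorder, entropy and harmonic functions. Ann. Probab. 43, 2015.
\bibitem{CWY26} G. Cui, Z. Wei, M. Yang. Accelerating the local push primitive for PageRank computation. arXiv:2609.12076, 2026.
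\bibitem{FRSCM19} K. Fountoulakis, F. Roosta-Khorasani, J. Shun, X. Cheng, M. W. Mahoney. Variational perspective on local graph clustering. Math. Program. 174, 2019. arXiv:1602.01886.
\bibitem{FY22} K. Fountoulakis, S. Yang. Open problem: running time complexity of accelerated $\ell_1$-regularized PageRank. COLT 2022.
\bibitem{GVY96} N. Garg, V. Vazirani, M. Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. SIAM J. Comput. 25, 1996.
\bibitem{GRST21} G. Goranci, H. R\"acke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021.
\bibitem{Gow98} W. T. Gowers. A new proof of Szemer\'edi's theorem for arithmetic progressions of length four. Geom. Funct. Anal. 8, 1998.
\bibitem{HKNO09} A. Hassidim, J. Kelner, H. Nguyen, K. Onak. Local graph partitions for approximation and testing. FOCS 2009.
\bibitem{HKS94} D. Haussler, M. Kearns, R. Schapire. Bounds on the sample complexity of Bayesian learning using information theory and the VC dimension. Machine Learning 14, 1994.
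\bibitem{HLW06} S. Hoory, N. Linial, A. Wigderson. Expander graphs and their applications. Bull. Amer. Math. Soc. 43, 2006.
\bibitem{KT02} J. Kleinberg, \'E. Tardos. Approximation algorithms for classification problems with pairwise relationships. J. ACM 49, 2002.
\bibitem{KSS21} A. Kumar, C. Seshadhri, A. Stolman. Random walks and forbidden minors III. FOCS 2021.
\bibitem{KL12} T. C. Kwok, L. C. Lau. Finding small sparse cuts locally by random walk. arXiv:1204.4666, 2012.
\bibitem{LR99} T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. J. ACM 46, 1999.
\bibitem{LXYZ26} R.-H. Li, Q. Xu, Y. Yang, J. Zhou. Nearly optimal personalized PageRank computation. arXiv:2610.06959, 2026.
\bibitem{Mad10} A. M\k{a}dry. Fast approximation algorithms for cut-based problems in undirected graphs. FOCS 2010.
\bibitem{OZ14} L. Orecchia, Z. A. Zhu. Flow-based algorithms for local graph clustering. SODA 2014.
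\bibitem{OT12} S. Oveis Gharan, L. Trevisan. Approximating the expansion profile and almost optimal local graph clustering. FOCS 2012.
\bibitem{Rac08} H. R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
\bibitem{ST13} D. Spielman, S.-H. Teng. A local clustering algorithm for massive graphs and its application to nearly linear time graph partitioning. SIAM J. Comput. 42, 2013.
\bibitem{CRD17} D. Wang, K. Fountoulakis, M. Henzinger, M. W. Mahoney, S. Rao. Capacity releasing diffusion for speed and locality. ICML 2017.
\bibitem{Zhou26} B. Zhou. Accelerated local algorithms for personalized and regularized PageRank. arXiv:2609.14918, 2026.
\bibitem{ZLM13} Z. A. Zhu, S. Lattanzi, V. Mirrokni. Local graph clustering beyond Cheeger's inequality. arXiv:1304.8132, 2013.
\end{thebibliography}
\end{document}
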